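\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\newtheorem{conj}[subsubsection]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\ad}{ad}
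\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\title{Hodge symmetry and the boundary of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hodge--Tate weights of a regular, potentially diagonalizable Galois representation of a CM field with large residual image satisfy Hodge symmetry. No self-duality, ordinarity or automorphy is assumed. We study Taylor--Wiles families of interior cohomology of the $\mathrm{U}(N,N)$ Shimura variety along the locus where the Galois representation is reducible. We show that the Galois action on cohomology forces this locus to come from the boundary. This gives an automorphy lifting theorem for $\GL_n$ with no symmetry hypothesis on the weight.
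\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hodge numbers of a pure motive are symmetric, and so is the weight of a regular algebraic cuspidal automorphic representation \cite{Clo}. The conjectures of Fontaine--Mazur and Langlands therefore predict that the Hodge--Tate weights of an irreducible geometric Galois representation at two complex conjugate embeddings determine each other, even when these embeddings induce different places. For characters this follows from the unit theorem. Calegari \cite{Cal} proved cases of it for ordinary two-dimensional representations of imaginary quadratic fields. For ordinary representations of any dimension it follows, under residual hypotheses, from \cite{ACC} and \cite{Qia}, because Hida theory allows one to change the weight. The question is also discussed in \cite{CM}, \cite{Pat} and \cite{Chi}.

Outside the ordinary case, automorphy lifting theorems start from a cusp form which has the same weight as the given representation, so that symmetry is among their hypotheses. Our goal is to make it a conclusion. We start from a principle of higher Coleman theory \cite{BP}: when cuspidal and usual cohomology vanish on opposite sides of one degree, interior cohomology varies in torsion-free families. We apply this principle to Taylor--Wiles families of \'etale cohomology, and we show that these families are forced to meet the boundary.

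\subsection{Setup}
Let $F$ be a CM or totally real field, with complex conjugation $c$ and Galois closure $\tilde F$. Let $p$ be an odd prime and fix $\overline{\qq}_p\simeq\mathbb{C}$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. A representation $r:G_F\to\GL_n(\overline\qq_p)$ is geometric if it is almost everywhere unramified and de Rham above $p$. It is regular if $\HT_\tau(r)$ consists of $n$ distinct integers for each $\tau:F\to\overline\qq_p$. It is automorphic if it is the representation $r_\pi$ attached to a regular algebraic cuspidal $\pi$.

\begin{conj}[Hodge symmetry]\label{conj}
If $r$ is irreducible and geometric, there is $w\in\ZZ$ such that $\HT_{\tau c}(r)=w-\HT_\tau(r)$ for all $\tau$.
\end{conj}

As in \cite[\S1.4]{BLGGT}, we say that two crystalline lifts of a local residual representation are connected if they lie on the same component of a crystalline lifting ring. A representation is potentially diagonalizable if, after restriction to an open subgroup, it is crystalline and connected to a sum of characters.

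\subsection{Hodge symmetry}
Our main result is the following.

\begin{thm}\label{thm-main}
Let $n\geq2$ and $p\geq7$. Assume that neither $p$ nor $[\tilde F(\zeta_p):\tilde F]$ divides $n$. Let $r:G_F\to\GL_n(\overline\qq_p)$ be geometric, regular, and potentially diagonalizable at the places above $p$. Assume that up to conjugation
$$\SL_n(k')\subseteq\bar r(G_{\tilde F})\subseteq\overline{\mathbb{F}}_p^\times\GL_n(k')$$
for some finite field $k'$. Then:
\begin{enumerate}
\item {\bf (Hodge symmetry)} Conjecture \ref{conj} holds for $r$.
\item {\bf (Potential automorphy)} $r$ becomes automorphic over a CM extension of $F$.
\item {\bf (Oddness)} If $F$ is totally real, every complex conjugation has trace $0$ or $\pm1$ on $r$.
\end{enumerate}
\end{thm}

In rank two we deduce a statement which has no auxiliary hypothesis.

\begin{coro}\label{coro-systems}
Every irreducible, regular, weakly compatible system of rank $2$ over a CM field satisfies Hodge symmetry.
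\end{coro}

\begin{rem}
We do not prove conjecture \ref{conj} in full. Regularity is essential to the method, and the residual hypotheses are used throughout. Potential diagonalizability is only used in section \ref{sec-change}. It holds in the Fontaine--Laffaille range \cite[lem. 1.4.3]{BLGGT}, and one may hope that it holds for all potentially crystalline representations (see \cite{BLL}). Point (3) uses \cite{CLH}, and so depends on Arthur's classification in the same way as that paper.
\end{rem}

\subsection{Automorphy lifting in arbitrary weight}
Theorem \ref{thm-main} follows from the potential automorphy of residual representations \cite{Qia} and the next result.

\begin{thm}\label{thm-lifting}
Let $F$ be an imaginary CM field, $n\geq2$ and $p\nmid2n$. Let $r:G_F\to\GL_n(\overline\qq_p)$ be geometric, regular, and potentially diagonalizable above $p$. Let $L_r/F$ be the extension cut out by $\bar r$, $\bar r^c$ and $\bar\epsilon$. Assume that:
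\begin{enumerate}
\item $\HH^1(\Gal(L_r/F),\ad\bar r)=0$.
\item The algebras $\overline{\mathbb{F}}_p[\bar r(\sigma)]$ span $\mathrm{M}_n(\overline{\mathbb{F}}_p)$, as $\sigma$ runs through the elements of $G_{F(\zeta_p)}$ for which each of $\bar r(\sigma)$ and $\bar r^c(\sigma)$ has distinct eigenvalues.
\item There is $\sigma\in G_F$ with $\bar r(\sigma)$ and $\bar r^c(\sigma)$ scalar and $\bar\epsilon(\sigma)\neq1$.
\item $\bar r$ is decomposed generic.
\item $\bar r\simeq\bar r_\pi$ for a regular algebraic cuspidal $\pi$ which is ordinary above $p$.
\end{enumerate}
Then $r$ is automorphic.
\end{thm}

Decomposed generic means that there is a prime $\ell\neq p$, totally split in $F$, such that at all places above $\ell$ the representation is unramified and its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\neq\ell$ for $i\neq j$.

\subsection{Interior cohomology and the boundary}
Let $s$ be an $N$-dimensional representation of $G_F$ and let $d=[F^+:\qq]$. We consider polarized deformations of $\bar s\oplus\bar s^{c\vee}\bar\epsilon^{-1}$. At half of the places above $p$ we ask that the first summand lifts to a subrepresentation, and at the other half that the second one does. There is no symmetry constraint on the weights in this problem. The proof has three steps.
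\begin{enumerate}
\item For well chosen Taylor--Wiles primes, the patched deformation space is irreducible over each local component. Its reducible locus has codimension $Nd-1$. The extension classes define a line bundle $\cL$ on the complement.
\item If the boundary does not contribute at the generic point of the reducible locus, then interior cohomology is Cohen--Macaulay there. The Galois action on it produces $Nd+1$ consecutive twists by $\cL$ of one sheaf, all Cohen--Macaulay. This is impossible. So the reducible locus comes from the boundary, that is, from $\GL_N$.
\item To start the argument we need one cusp form on $\mathrm{U}(N,N)$ on the right local component. We obtain it by automorphic induction.
\end{enumerate}

\subsection{A toy model: matrices of rank one}
Let $A=k[x_1,\dots,x_a,y_1,\dots,y_b]$ with $\deg x_i=1$, $\deg y_j=-1$ and $a,b\geq2$. Then $A_0$ is the ring of functions on $a\times b$ matrices of rank at most one. It is classical that exactly $a+b-1$ of the $A_0$-modules $A_j$ are Cohen--Macaulay; this range appears in Van den Bergh's non-commutative resolutions \cite{VdB}. In our situation the $x_i$ and $y_j$ are extension classes in the two directions, and $a+b=Nd$. The Galois representation in the cohomology of the Shimura variety is a tensor product of $d$ representations $\wedge^N$, which is spread over $Nd+1$ degrees. Two degrees do not fit, and the boundary has to account for them.

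This picture is suggested by the conjectural description of the cohomology of Shimura varieties by coherent sheaves on stacks of Galois representations \cite{Zhu}, \cite{EGH}. We make no use of these conjectures. The use of the boundary of $\mathrm{U}(N,N)$ to study $\GL_N$ goes back to \cite{HLTT}, \cite{Sch} and \cite{ACC}, where one passes from classes on $\GL_N$ to cusp forms. Step (2) goes in the opposite direction.

\medskip
Throughout, $E/\qq_p$ is a finite extension with ring of integers $\ocal$, uniformizer $\varpi$ and residue field $k$. We enlarge it freely. In particular, the irreducible components of the local lifting rings we consider, and of their special fibers, are geometrically irreducible.

\section{Algebraic preliminaries}

\subsection{Twists of Cohen--Macaulay modules}

\begin{lem}\label{lem-window}
Let $(R,\fm)$ be a Noetherian local ring with punctured spectrum $U$, and let $a,b\geq2$. Let $\cL$ be a line bundle on $U$. Assume that $\cL$ is generated by sections $x_1,\dots,x_a$, that $\cL^{-1}$ is generated by sections $y_1,\dots,y_b$, and that the products $x_iy_j$ come from $\fm$. Let $\cN$ be a coherent sheaf on $U$. Assume that for $a+b$ consecutive integers $j$, the sheaf $\cN\otimes\cL^j$ is the restriction of a finite $R$-module $M_j$ of depth at least $a+b-1$. Then $\cN=0$.
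\end{lem}

\begin{proof}
We may assume that $0\leq j\leq a+b-1$. The depth hypothesis gives $M_j=\HH^0(U,\cN\otimes\cL^j)$ and $\HH^i(U,\cN\otimes\cL^j)=0$ for $0<i<a+b-2$. The Koszul complex of the $x_i$,
$$0\to\cN\to(\cN\otimes\cL)^a\to\cdots\to(\cN\otimes\cL^{a-1})^a\to\cN\otimes\cL^a\to0,$$
is exact. Since $b\geq2$, its terms have no cohomology in degrees $1,\dots,a-1$. It follows that $M_a=\sum x_iM_{a-1}$. The Koszul complex of the $y_j$ with last term $\cN\otimes\cL^{a-1}$ involves the twists $a-1,\dots,a+b-1$, and it gives in the same way $M_{a-1}=\sum y_jM_a$. Hence $M_a=\fm M_a$, and $M_a=0$.
\end{proof}

\subsection{Bilinear equations}\label{sec-bilinear}
A grading on a complete local ring $A$ is an action of $\mathbb{G}_m$, or equivalently a decomposition $A=\prod_{j\in\ZZ}A_j$. Let $\Lambda$ be a complete Noetherian local ring with residue field $k$, let $a,b\geq1$, and let
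$$P=\Lambda[[t_1,\dots,t_g,x_1,\dots,x_{a+a'},y_1,\dots,y_{b+b'}]],$$
where $t,x,y$ have degrees $0,1,-1$. Let $f\in P_1^{a'}$ and $f'\in P_{-1}^{b'}$. We call $(f,f')$ \emph{non-degenerate} if, modulo $\fm_\Lambda$ and $(t,x,y)^3$, we have $f=\Phi(t)x$ and $f'=\Psi(t)y$ for matrices $\Phi,\Psi$ of linear forms in $t$ with the following property: for all $x\neq0$ and $y\neq0$ over $\bar k$, the map $t\mapsto(\Phi(t)x,\Psi(t)y)$ is surjective onto $\bar k^{a'+b'}$.

\begin{lem}\label{lem-domain}
Let $(f,f')$ be non-degenerate, let $A=P/(f,f')$, and assume that $\Lambda$ is a domain.
\begin{enumerate}
\item $A$ is a domain, and $\dim A_0=\dim\Lambda+g+a+b-1$.
\item The ideal $\eta=A_1A_{-1}$ of $A_0$ is prime of height $a+b-1$, and $A_0/\eta=\Lambda[[t]]$.
\item After localization at $\eta$, the modules $A_1$ and $A_{-1}$ are generated by $a$ and $b$ elements respectively.
\end{enumerate}
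\end{lem}

\begin{proof}
Consider the affine $\bar k$-scheme $\Phi(t)x=\Psi(t)y=0$. Its open subset where $x\neq0$ and $y\neq0$ is a vector bundle over the space of such pairs $(x,y)$, and has dimension $g+a+b$. The three remaining strata have dimensions $g+a$, $g+b$ and $g$. So this scheme is an irreducible, generically smooth complete intersection, and is therefore integral. It follows that $(f,f')$ is a regular sequence on $P/\fm_\Lambda$, that $A$ is flat over $\Lambda$, and that the associated graded ring of $A/\fm_\Lambda$ is geometrically integral.

Choose monomials forming a basis of this graded ring. By flatness, every element of $A$ is uniquely a formal $\Lambda$-linear combination of them. The same holds for the ring $A'$ obtained by replacing $\Lambda$ with a complete discrete valuation ring $\Lambda'$ dominating it. Thus $A\subseteq A'$. The ring $A'$ is flat over $\Lambda'$ with integral special fiber, so it is a domain.

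The domain $\bigoplus A_j$ is of finite type and transcendence degree one over $A_0$, and its completion at the graded maximal ideal is $A$. The dimension formula gives $\dim A_0=\dim A-1$. This proves (1). Point (2) follows, because $f$ and $f'$ vanish when $x=y=0$.

For a row vector $z\neq0$, the $a+a'$ linear forms $z\Phi(t)$ are independent. So the $t$ for which $\Phi(t)$ has rank $<a'$ form a set of dimension at most $(a'-1)+g-(a+a')<g$. Write $f=\tilde\Phi x$ with $\tilde\Phi$ a matrix over $P_0$. Some maximal minor of $\tilde\Phi$ is non-zero in $k[[t]]$, hence invertible at $\eta$, and we can eliminate $a'$ of the $x_i$. The same argument applies to the $y_j$.
\end{proof}

\subsection{A criterion for isotypy}
The following is a variant of results of \cite{BLR} and \cite{Nek}.

\begin{lem}\label{lem-isotypic}
Let $V$ and $M$ be finite-dimensional representations of a group $\Gamma$ over an algebraically closed field of characteristic $0$. Assume that the Zariski closure $H_V$ of $\Gamma$ in $\GL(V)$ is connected, that $V$ is irreducible, and that its weights form a single Weyl orbit. Assume that each $\gamma\in\Gamma$, acting on $M$, is killed by its characteristic polynomial on $V$. Then $M$ is a sum of copies of $V$.
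\end{lem}

\begin{proof}
The last assumption holds on the closure $H$ of $\Gamma$ in $\GL(V)\times\GL(M)$. So the kernel $H_u$ of $H\to H_V$ is unipotent, and $H=H_u\rtimes H_V$. Let $T$ be a maximal torus of $H_V$. The weights of $M$ are weights of $V$, so $M|_{H_V}$ is a sum of copies of $V$. If $u\in H_u$ commutes with $T$ and $t\in T$ is generic, then $tu$ is killed by a separable polynomial, so $u=1$. Thus $\mathrm{Lie}\,H_u$ has no zero weight. But it is contained in $\End(M)$, whose weights lie in the root lattice, and every non-zero representation with weights in the root lattice has a zero weight. Hence $H_u=1$.
\end{proof}

\section{Deformations of a reducible representation}

\subsection{The residual representation}\label{sec-residual}
Until the end of section \ref{sec-interior} we fix the following data.

Let $F$ be an imaginary CM field and $d=[F^+:\qq]$. Let $S_p$ be the set of places of $F^+$ above $p$. We assume given a partition $S_p=S^+\sqcup S^-$ with $\sum_{v\in S^\pm}[F^+_v:\qq_p]=d/2$. Let $S_r$ be a finite set of places of $F^+$ prime to $p$. We assume that every rational prime which ramifies in $F$ or lies below $S_p\cup S_r$ splits in an imaginary quadratic subfield of $F$. For each place $v$ of $F^+$ which splits in $F$ we choose a place $\tilde v$ above it.

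Let $N\geq2$ with $p\nmid2N$. Let $\bar s:G_F\to\GL_N(k)$ be unramified outside $S_p\cup S_r$. We put $s'=s^{c\vee}\epsilon^{-1}$ for any representation $s$, and $\bar\rho=\bar s\oplus\bar s'$. Let $L/F$ be the extension cut out by $\bar\rho$ and $\bar\epsilon$. We call $\sigma\in G_{F(\zeta_p)}$ \emph{regular} if $\bar\rho(\sigma)$ has $2N$ distinct eigenvalues. We assume:
\begin{itemize}
\item[(R1)] $\HH^1(\Gal(L/F),\ad\bar s)=0$.
\item[(R2)] The algebras $k[\bar s(\sigma)]$, for $\sigma$ regular, span $\mathrm{M}_N(k)$.
\item[(R3)] There is $\gamma_0\in G_{F(\zeta_p)}$ with $\bar\rho(\gamma_0)=\mathrm{diag}(\zeta1_N,\zeta^{-1}1_N)$, where $\zeta$ has prime order $>2N$. There is $\gamma_1\in G_F$ with $\bar s(\gamma_1)$ and $\bar s'(\gamma_1)$ scalar and $\bar\epsilon(\gamma_1)\neq1$.
\item[(R4)] For $v\in S_p\cup S_r$, the character $\bar\epsilon$ is trivial on $G_{F_{\tilde v}}$, the representation $\bar\rho$ is unramified at $\tilde v$, and $\bar\rho(\mathrm{Frob}_{\tilde v})$ is a non-trivial power of $\bar\rho(\gamma_0)$.
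\item[(R5)] $\bar\rho$ is decomposed generic.
\end{itemize}
By (R2), $\bar s$ is absolutely irreducible. We take $\gamma_0$ of pro-order prime to $p$.

We fix a complex conjugation $c\in G_{F^+}$. A \emph{polarization} of a representation $\rho$ of $G_F$ is a perfect symmetric pairing with $\langle\rho(g)u,\rho(cgc)u'\rangle=\epsilon(g)^{-1}\langle u,u'\rangle$. We give $\bar\rho$ the polarization for which the two summands are isotropic. The group $G_{F^+}$ acts on $\ad\bar\rho$, with $c$ acting as minus the adjoint \cite[\S2.1]{CHT}. We have
$$\ad\bar\rho=\fl\oplus\fn^+\oplus\fn^-,\qquad\fl=\Ind_F^{F^+}\ad\bar s,\quad\fn^+=\Hom(\bar s',\bar s),\quad\fn^-=\Hom(\bar s,\bar s').$$
The trace form makes $\fl$ self-dual and $\fn^+$ dual to $\fn^-$. Any complex conjugation has a fixed space of dimension $N(N-1)/2$ on $\fn^\pm$.

Choose $i$ such that the scalar by which $\gamma_1\gamma_0^i$ acts on $\fn^+$ is different from $1$ and $\bar\epsilon(\gamma_1)^{\pm1}$. Let $S_a$ consist of two further places of $F^+$, of distinct odd residue characteristics, lying below unramified degree one places of $F$ with Frobenius $\gamma_1\gamma_0^i$ in $L$. Every lift of $\bar\rho$ is unramified at these places. We put $S=S_p\cup S_r\cup S_a$, and we let $S_F$ be the set of places of $F$ above $S$. For $v\in S_r\cup S_a$ we have $\mathrm{R}\Gamma(F_v^+,\fn^\pm)=0$. For $v\in S_p$ this complex is concentrated in degree $1$.

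\subsection{The graded deformation ring}
A Taylor--Wiles set $Q$ is a finite set of places $q\notin S$ of $F^+$, split in $F$, such that $\mathrm{Frob}_{\tilde q}$ is regular. For such a place, $\mathrm{R}\Gamma(F^+_q,\fn^\pm)=0$, and every lift of $\bar\rho|_{G_{F_{\tilde q}}}$ is a sum of characters.

We consider the polarized lifts $\rho$ of $\bar\rho$ which are unramified outside $S\cup Q$, for which $\rho(\gamma_0)$ is block diagonal, and which satisfy:
\begin{itemize}
\item[$(*)$] for $v\in S^+$ (resp. $S^-$), $\rho|_{G_{F_{\tilde v}}}$ preserves a direct summand lifting $\bar s$ (resp. $\bar s'$).
\end{itemize}
By (R4) this summand is a generalized eigenspace of a Frobenius lift. It is therefore unique, and $(*)$ is a closed condition. Conjugation by $\mathrm{diag}(z1_N,z^{-1}1_N)$ fixes $\bar\rho$ and its polarization, so it grades the lifting ring. We normalize the grading so that the entries of the upper right block of $\rho$ have degree $1$.

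The formal completion of $\SL_N\times\GL_N$ acts freely on the lifts by conjugation. We cut out a slice for this action by functions of degree $0$, and let $R_Q$ be the resulting graded ring. It carries a homogeneous universal lift. The quotient $R_{Q,0}/R_{Q,1}R_{Q,-1}$ classifies block diagonal deformations, so it is the universal deformation ring of $\bar s$ unramified outside $S\cup Q$.

\begin{lem}\label{lem-traces}
The ring $R_{Q,0}$ is topologically generated by the traces of $\rho$. At a prime of $R_{Q,0}$ which does not contain $R_{Q,1}R_{Q,-1}$, the representation $\rho$ is absolutely irreducible.
\end{lem}

\begin{proof}
The two block projectors $e_1,e_2$ lie in $\ocal[\rho(\gamma_0)]$. By Carayol's lemma, the $\tr(e_1\rho(g))$ generate the deformation ring of $\bar s$. The entries of the upper right blocks $B(g)$ span the degree $1$ part of the cotangent space, so they generate $R_{Q,1}$ over $R_{Q,0}$. Likewise the entries of the lower left blocks $C(h)$ generate $R_{Q,-1}$. Let $u,u'\in\ocal[\rho(G_F)]$ lift matrix units of the first and second block. Then $\tr(e_1ue_1\rho(g)e_2u'e_2\rho(h))$ is congruent to a product $B(g)_{ij}C(h)_{kl}$ modulo $\fm_{R_{Q,0}}R_{Q,1}R_{Q,-1}$, and all such products arise. The first claim follows by Nakayama's lemma.

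At a prime as in the second claim, the algebra generated by $\rho$ contains both diagonal blocks and non-zero elements of both off-diagonal blocks. It is then the full matrix algebra.
\end{proof}

For $v\in S$, the restriction of $\rho$ to $G_{F_{\tilde v}}$ has two canonical graded pieces (it is their direct sum if $v\nmid p$). They lift $\bar s$ and $\bar s'$. This amounts to a lift $s_w$ of $\bar s|_{G_{F_w}}$ for each $w\in S_F$, with coefficients of degree $0$. We adjoin $N^2|S_F|$ variables $X$ of degree $0$, parametrizing the bases of the $s_w$, and put $R_Q^\square=R_Q[[X]]$. Let $R^{loc}$ be the completed tensor product over $w\in S_F$ of the unrestricted lifting rings of $\bar s|_{G_{F_w}}$. We obtain a map $R^{loc}\to R^\square_{Q,0}$.

The tangent space of $R_Q^\square$ in the directions $\fn^\pm$ is the $\HH^1$ of
$$\mathrm{R}\Gamma_\cS(\fn^\pm)=\mathrm{Cone}\Big(\mathrm{R}\Gamma(G_{F^+,S\cup Q},\fn^\pm)\to\bigoplus_{v\in S^\mp}\mathrm{R}\Gamma(F^+_v,\fn^\pm)\Big)[-1].$$
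This complex is independent of $Q$ and is concentrated in degrees $1$ and $2$. The Euler characteristic formulas give
\begin{equation}\label{eq-euler}
h^1_\cS(\fn^\pm)-h^2_\cS(\fn^\pm)=\frac{dN(N+1)}2-\frac{dN^2}2=\frac{Nd}2.
\end{equation}
By Poitou--Tate duality, $\HH^2_\cS(\fn^\pm)^\vee$ is the group of classes in $\HH^1(G_{F^+,S},\fn^\mp(1))$ which are trivial at $S^\pm$. From now on $a=b=Nd/2$, $a'=h^2_\cS(\fn^+)$ and $b'=h^2_\cS(\fn^-)$. Note that $a\geq2$.

\subsection{Taylor--Wiles primes}
Taylor--Wiles primes cannot remove the obstruction groups $\HH^2_\cS(\fn^\pm)$. We use them instead to put the corresponding equations in general position. The argument uses pairs of primes, in the spirit of \cite{KLR}. For the role of cup products in reducible deformation theory, compare \cite{WWE}.

\begin{prop}\label{prop-TW}
There are Taylor--Wiles sets $Q_j$, $j\geq1$, all of the same cardinality $e$, with the following properties. The places $\tilde q$, for $q\in Q_j$, have degree one. Their residue characteristics are distinct, unramified in $F$, not below $S$, and congruent to $1$ modulo $p^j$. Moreover:
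\begin{enumerate}
\item The algebras $k[\bar\rho(\mathrm{Frob}_{\tilde q})]$ span $\fl$, and no non-zero class of $\HH^1(G_{F,S},\ad\bar s(1))$ is trivial at all places above $Q_j$.
\item Let $P$ be as in section \ref{sec-bilinear}, with $\Lambda=R^{loc}$ and $g=2Ne-N^2d+1$. There is a graded surjection of $R^{loc}$-algebras $P/(f,f')\to R^\square_{Q_j}$ with $(f,f')$ non-degenerate.
\item For each $q\in Q_j$, the $2N$ eigenvalues of a generator of tame inertia at $\tilde q$ have linearly independent linear terms in $t$ modulo $\fm_\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choice of the primes.} Let $x\in\HH^1_\cS(\fn^+)$, $x^*\in\HH^2_\cS(\fn^+)^\vee$, $y\in\HH^1_\cS(\fn^-)$ and $y^*\in\HH^2_\cS(\fn^-)^\vee$, represented by cocycles with coefficients in $\bar k$. Using the bracket, we form the $2$-cocycle
$$\omega=[x\cup x^*]+[y\cup y^*]$$
with values in $\fl(1)$. It is trivial at every place: at $v\in S$ one factor of each product is trivial, and elsewhere the factors are unramified. The group of locally trivial classes in $\HH^2(F^+,\fl(1))$ is dual to that in $\HH^1(F,\ad\bar s)$, which vanishes by (R1). Hence $\omega=d\beta$ for a cochain $\beta$. We choose $\beta$ for tensor products of basis vectors and extend by linearity.

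Let $\Sigma\supseteq S$ be a finite set outside which these cochains are unramified. Let $L'\supseteq L$ be a finite Galois extension of $F^+$, unramified outside $\Sigma$, through which factor the $x,x^*,y,y^*,\beta$ and all cocycles of $G_{F^+,\Sigma}$ with values in $\fl(1)$. Let $\mathfrak G$ be the image of $G_{F(\zeta_{p^\infty})}$ in $\Gal(L'/F)$. By (R1), $\Gal(L/F)$ has no quotient of order $p$, so $\mathfrak G$ surjects onto $\Gal(L/F(\zeta_p))$. Using the Chebotarev theorem, we form $Q_j$ by choosing \emph{two} places outside $\Sigma$ with Frobenius $\sigma$ for \emph{every} regular $\sigma\in\mathfrak G$.

\emph{Proof of (1).} The first claim follows from (R2), since the set of regular elements is stable under conjugation by $c$. The element $\gamma_1$ is central in $\Gal(L(\zeta_{p^\infty})/F)$ and acts by a non-trivial scalar on $\ad\bar s(1)$. So a non-zero class $z$ is non-zero on $G_{L(\zeta_{p^\infty})}$. By (R2) there are a regular $\sigma\in\mathfrak G$, an $h\in k[\bar s(\sigma)]$ and a $u\in G_{L(\zeta_{p^\infty})}$ with $\tr(hz(u))\neq0$. Then $z$ is non-trivial at a place with Frobenius $\sigma$ or $u\sigma$.

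\emph{The presentation.} We count the degree $0$ part of the tangent space of $R^\square_{Q_j}$ over $R^{loc}$. The fiber of $\mathrm{R}\Gamma(G_{F,S\cup Q_j},\ad\bar s)\to\bigoplus_{w\in S_F}\mathrm{R}\Gamma(F_w,\ad\bar s)$ has $h^1-h^2=-N^2d$. By (1) and duality it has $h^2=2Ne$, coming from the places above $Q_j$. There is one further direction, which rescales all the framings at once. The total is $g$, so we get a graded surjection $P\to R^\square_{Q_j}$.

Let $R^{red}$ be the quotient of $R^\square_{Q_j}$ by the elements of non-zero degree, and let $B=R^\square_{Q_j,1}\otimes_{R^\square_{Q_j,0}}R^{red}$. For an $R^{red}$-module $I$ of finite length, $\Hom(B,I)$ classifies block upper triangular lifts to $R^{red}\oplus I$. Thus $\Hom(B,I)=\HH^1_\cS(\fn^+_{R^{red}}\otimes I)$. The complex $\mathrm{R}\Gamma_\cS(\fn^+_{R^{red}})$ is perfect and commutes with base change. By \eqref{eq-euler} it has a minimal model $\Phi:(R^{red})^{a+a'}\to(R^{red})^{a'}$. Therefore $B$ has generators $x_i$ with relations $\Phi x=0$.

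We lift $\Phi$ and correct it by a matrix with entries in $R^\square_{Q_j,1}R^\square_{Q_j,-1}$. This gives relations $f=\tilde\Phi x$ which hold in $R^\square_{Q_j}$, with $\tilde\Phi$ a matrix over $P_0$. The value of $\Phi$ on a tangent vector $t$ is the connecting map $x\mapsto[t\cup x]$ from $\HH^1_\cS(\fn^+)$ to $\HH^2_\cS(\fn^+)$. We define $f'$ in the same way.

\emph{Tangent vectors.} Let $\sigma\in\mathfrak G$ be regular, let $u$ be the commutator of two elements $g_1,g_2\in G_L$, and let $q\neq q'$ in $Q_j$ have Frobenius elements $\sigma$ and $u\sigma$. At both places, local duality identifies $\HH^1(\fl)/\HH^1_{ur}(\fl)$ with $\fl^\sigma=k[\bar\rho(\sigma)]$. Every cocycle of $G_{F^+,\Sigma}$ with values in $\fl(1)$ has the same value at $\sigma$ and $u\sigma$. So by Poitou--Tate duality, for any $h\in\fl^\sigma$ there is a class $t\in\HH^1(F^+,\fl)$ which is trivial at $\Sigma$, has ramified parts $h$ at $q$ and $-h$ at $q'$, and is unramified elsewhere. It defines a tangent vector over $R^{loc}$. The case $u=1$ proves (3).

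\emph{Non-degeneracy.} Assume that $x\neq0$, $y\neq0$ and $(x^*,y^*)\neq0$. We have to find $t$ such that
$$\lambda(t)=\langle[t\cup x],x^*\rangle+\langle[t\cup y],y^*\rangle$$
is non-zero. Take $t$ as above. We compute the Poitou--Tate pairing using the primitive $-t\cup\beta$ of the $3$-cocycle $t\cup\omega$. The local terms vanish at $\Sigma$, where $t$ is a coboundary, and at the places where everything is unramified. At $v\in\{q,q'\}$ we can write uniquely $x=dx_v$ and $y=dy_v$. The local term is then the pairing of $t$ with the unramified cocycle $\beta-[x_v\cup x^*]-[y_v\cup y^*]$. Since $x,x^*,y,y^*$ vanish at $u$, the last two summands take the same values on the two Frobenius elements, and $\beta(u\sigma)=\beta(u)+\beta(\sigma)$. We find $\lambda(t)=\pm\tr(h\beta(u))$, where
$$\pm\beta(u)=[x(g_1),x^*(g_2)]-[x(g_2),x^*(g_1)]+[y(g_1),y^*(g_2)]-[y(g_2),y^*(g_1)].$$
As the $\fl^\sigma$ span $\fl$, it suffices to show that this bilinear expression is not identically zero.

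The central subgroup of $\Gal(L/F)$ generated by $\gamma_0$ and $\gamma_1$ acts on $\fn^+$, $\fn^-(1)$, $\fn^-$ and $\fn^+(1)$ by four distinct non-trivial characters. Hence the $\bar k$-span of the values of $(x,x^*,y,y^*)$ on $G_L$ is a direct sum $W_x\oplus W_{x^*}\oplus W_y\oplus W_{y^*}$ of $G_F$-submodules, and each summand is non-zero if the class is. Suppose for example that $x^*\neq0$. The images of the elements of $W_{x^*}$ generate $\bar s'$, which is irreducible. So $W_xW_{x^*}\neq0$, and $[W_x,W_{x^*}]\neq0$. This proves (2).
\end{proof}

\section{Shimura varieties}

\subsection{Cohomology and Galois representations}\label{sec-coho}
For each $\tau:F\to E$ we fix a set $h_\tau$ of $N$ distinct integers. We assume:
\begin{itemize}
\item[(W1)] If $\tau$ induces $\tilde v$ with $v\in S^+$ (resp. $S^-$), then every element of $h_\tau$ is smaller (resp. larger) than every element of $1-h_{\tau c}$.
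\end{itemize}
We put $H_\tau=h_\tau\cup(1-h_{\tau c})$. Let $\mathrm{U}(N,N)$ be the quasi-split unitary group of $F/F^+$. Its Shimura varieties $X_K$ have dimension $D=N^2d$ and are defined over $\tilde F$. We take $K$ to be Iwahori at $S_r$, pro-$v$ Iwahori at $v\in S_a$, and hyperspecial elsewhere. It is neat.

For a regular algebraic, conjugate self-dual, cuspidal $\Pi$ on $\GL_{2N}/F$, we write $\rho_\Pi=r_\Pi\otimes\epsilon^{N-1}$. This representation admits a polarization \cite{BC} and satisfies local-global compatibility \cite[thm. 2.1.1]{BLGGT}, \cite{Car}. Let $\mathcal V$ be the standard $\ocal$-local system on $X_K$ corresponding to $\HT_\tau(\rho_\Pi)=H_\tau$. We allow ourselves to twist it by a character $\chi$ of $p$-power order of the Iwahori subgroups at $S_r$. Unless stated otherwise $\chi=1$. Let $\mathbb T^S$ be the spherical Hecke algebra at the split places outside $S$, and let $\fm$ be its maximal ideal attached to $\bar\rho$. We write $\overline\HH^i$ for the image of $\HH^i_c$ in $\HH^i$. We use the following results, which hold at any neat level.

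\begin{itemize}
\item[(A)] {\bf (Vanishing)} Since $\bar\rho$ is decomposed generic of length two, $\HH^i(X_K,\mathcal V/\varpi)_\fm=0$ for $i<D$ and $\HH^i_c(X_K,\mathcal V/\varpi)_\fm=0$ for $i>D$ (\cite[thm. 1.1]{CS}, \cite[thm. 4.3.3]{ACC}).

\item[(B)] {\bf (Base change)} The group $\overline\HH^D(X_K,\mathcal V)_\fm[1/p]$ is a semisimple Hecke module made of discrete automorphic representations. Their base change is a sum of conjugate self-dual discrete representations \cite{Shi}. As $\bar s$ is irreducible and $\bar s'$ is not a cyclotomic twist of $\bar s$, it is a cuspidal $\Pi$. Conversely, a cuspidal $\Pi$ of the right weight, level and residual representation descends \cite[\S5]{Lab} to a cuspidal cohomological representation, which contributes to $\overline\HH^D$ by (A).

\item[(C)] {\bf (Congruence relation)} Let $\tau$ run through elements of $G_\qq$ representing the CM type of the Shimura datum. On the $\Pi$-part of $\overline\HH^D$, each $g\in G_{\tilde F}$ is killed by the characteristic polynomial of
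$$\kappa(g)\bigotimes_\tau\wedge^N\rho_\Pi(\tau^{-1}g\tau).$$
Here $\kappa$ is a fixed monomial in $\epsilon$ and the characters $\det\rho_\Pi(\tau^{-1}\cdot\tau)$. This follows by the Chebotarev theorem from the Eichler--Shimura relation at split primes \cite{Wed}, \cite{DHKZ}, applied to the product of $X_K$ with a zero-dimensional Shimura variety, which is of PEL type \cite{RSZ}.

\item[(D)] {\bf (The boundary)} After localization at $\fm$, only the Siegel stratum contributes to the cohomology of the Borel--Serre boundary $\partial X_K$ \cite[\S2.4]{ACC}. This stratum is a finite union of torus bundles over locally symmetric spaces $Y$ for $\GL_N/F$. Under the Satake transform, an eigensystem on $Y$ with Galois representation $s\epsilon^{1-N}$ gives the eigensystem of $s\oplus s'$.

\item[(E)] {\bf (The group $\GL_N$)} The Hecke algebra of $Y$ at a non-Eisenstein maximal ideal carries a Galois representation, modulo an ideal whose nilpotence degree depends only on $N$ and $F$ \cite{Sch}. At places with level between the pro-$v$ Iwahori and the Iwahori, whose residue characteristic is not $p$ and splits in an imaginary quadratic subfield, the characteristic polynomials of the local Weil group are given by the Hecke operators of the diagonal torus \cite[thm. 3.1.1]{ACC}. The eigensystems of characteristic zero are cuspidal \cite[thm. 2.4.10]{ACC}. Each cuspidal representation which contributes does so in degree $dN(N-1)/2+i$ with multiplicity proportional to $\binom{Nd-1}{i}$ \cite[lem. 3.14]{Clo}.
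\end{itemize}

We also need Hecke operators at $p$. For $v\in S_p$ and $1\leq i\leq2N$, let $\delta_{v,i}$ be the crystalline character of $G_{F_{\tilde v}}$ which is trivial on a chosen uniformizer and whose $\tau$-weight is the sum of the $i$ smallest elements of $H_\tau$. The $i$-th minuscule operator at $\tilde v$, rescaled in the usual way by the lowest weight of $\mathcal V$, acts on integral cohomology. After multiplying it by a unit we get an operator $T_{v,i}$ whose eigenvalue on $\Pi$ is the trace of crystalline Frobenius on $\wedge^i\rho_\Pi\otimes\delta_{v,i}^{-1}$. By weak admissibility, this is a unit if and only if $\rho_\Pi|_{G_{F_{\tilde v}}}$ has a subrepresentation $W_i$ with the $i$ smallest weights. In that case it reduces to the value of $\det\overline W_i$ on the uniformizer.

List the $2N$ characters of $\bar\rho|_{G_{F_{\tilde v}}}$, starting with those of $\bar s$ if $v\in S^+$ and with those of $\bar s'$ if $v\in S^-$. Let $\theta_{v,i}$ be the product of the Frobenius values of the first $i$ of them. We let $\fM$ be generated by $\fm$ and the $T_{v,N}-\theta_{v,N}$. In the \emph{ordinary case} we also include $T_{v,i}-\theta_{v,i}$ for all $i$. What follows applies to both cases.

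Let $R^{loc}_\chi$ be the quotient of $R^{loc}$ defined by the following conditions. Above $p$ we take the reduced, $p$-torsion free crystalline lifting rings of weights $h_\tau$. Above $S_r$ we ask that inertia has the characteristic polynomial given by $\chi$. By \cite{Kis} and \cite[prop. 3.1]{Tay}, every component of $R^{loc}_\chi$ has characteristic zero and dimension $1+N^2|S_F|+dN(N-1)$, for the characters $\chi$ used below.

For a Taylor--Wiles set $Q$, let $K_0(Q)\subseteq K$ be Iwahori at $Q$. Let $K_1(Q)$ be the kernel of its map to the maximal $p$-quotient $\Delta_Q$ of $\prod_q(k(q)^\times)^{2N}$. At these levels we also localize at the ideal of the operators $U_{q,i}$ given by an ordering of the eigenvalues of $\bar\rho(\mathrm{Frob}_{\tilde q})$, and we keep the notation $\fM$.

\begin{lem}\label{lem-RtoT}
The ring $R_{Q,0}$ surjects onto the image $\mathbb T_Q$ of $\mathbb T^{S\cup Q}$ in the endomorphisms of $\overline\HH^D(X_{K_1(Q)},\mathcal V)_\fM$. This image contains $\Delta_Q$, and the map $R^{loc}\to\mathbb T_Q[[X]]$ factors through the reduced quotient of $R^{loc}_\chi$.
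\end{lem}

\begin{proof}
By (A) and (B), $\mathbb T_Q$ is reduced and $p$-torsion free. Let $\Pi$ be an eigensystem. After extending scalars, $\rho_\Pi$ has a self-dual stable lattice, which is the sum of two eigenspaces of $\gamma_0$. One of them reduces to a subrepresentation, which is isotropic because $\bar s\not\simeq\bar s'$. We multiply it by $z^{-1}$ and the other one by $z$, where $z$ has small positive valuation. The new lattice is stable and self-dual, and its reduction is $\bar\rho$. Since $\zeta$ has order $>2N$, the value of $T_{v,N}$ forces $\overline W_N$ to be the block prescribed by $(*)$. So $\Pi$ gives a point of $R_Q$.

By lemma \ref{lem-traces}, the image of $R_{Q,0}$ in the product of these points is $\mathbb T_Q$. The other claims follow from local-global compatibility. In particular $\Delta_Q$ acts through the characters of inertia at $Q$.
\end{proof}

\subsection{Patching}
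We first check the usual level-lowering lemma, without any bound on $p$.

\begin{lem}\label{lem-level}
Pullback followed by projection identifies the mod $\varpi$ cohomology at level $K$, localized at $\fM$, with that at level $K_0(Q)$. The same holds for compactly supported and boundary cohomology, and for $Y$ with any ordering of the Frobenius eigenvalues.
\end{lem}

\begin{proof}
We treat one place $q$, where the group is $\GL_m$. Since $|k(q)|=1$ in $k$, the Iwahori--Hecke algebra over $k$ is $k[\ZZ^m\rtimes\mathfrak S_m]$. We have $\mathrm{res}\circ\mathrm{tr}=\sum_{w\in\mathfrak S_m}w$. For $\theta\in k[\ZZ^m]$, the operator $\mathrm{tr}\circ\theta\circ\mathrm{res}$ is the spherical operator with Satake transform $\sum_ww(\theta)$. Choose $\theta$ equal to $1$ at the chosen ordering and to $0$ at the other ones, to sufficiently high order. Then $\theta\circ\mathrm{res}$ and $\mathrm{tr}$ are inverse to each other on the two localizations.
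\end{proof}

We now patch along the sets $Q_j$ of proposition \ref{prop-TW}, using a non-principal ultrafilter as in \cite[\S6.4]{ACC}. Let $S_\infty=\ocal[[\ZZ_p^{2Ne}]][[X]]$. For an open ideal $J$ and $j$ large, $S_\infty/J$ is a representation of $\Delta_{Q_j}$, and we put
$$C_j(J)=\mathrm{R}\Gamma(X_{K_0(Q_j)},\mathcal V\otimes S_\infty/J)_\fM.$$
By lemma \ref{lem-level}, the minimal models of these complexes have fixed ranks. We take the ultralimit in $j$ and the inverse limit in $J$, and we do the same with compact support and on the boundary. This gives an exact triangle $C_c\to C\to C_\partial$ of perfect complexes of $S_\infty$-modules. Its specialization at the augmentation $S_\infty\to\ocal$ is the triangle at level $K$. By (A), $C$ has amplitude in degrees $\geq D$ and $C_c$ in degrees $\leq D$.

The ring $\mathbf T=\prod_j(\mathbb T^{S\cup Q_j}\otimes_\ocal S_\infty)$ acts on these complexes in the derived category, through a finite $S_\infty$-algebra. We define the \emph{patched interior cohomology} and its mod $\varpi$ version:
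$$M=\mathrm{Im}\big(\HH^D(C_c)\to\HH^D(C)\big),\qquad\overline M=\mathrm{Im}\big(\HH^D(C_c/\varpi)\to\HH^D(C/\varpi)\big).$$

On the Galois side, let $(f,f')$ be the ultralimit in $P$ of the relations of proposition \ref{prop-TW}. It is non-degenerate, since there are only finitely many possible quadratic terms. We put
$$R_\infty=P/(f,f')\otimes_{R^{loc}}R^{loc}_\chi.$$

\begin{prop}\label{prop-patched}
\begin{enumerate}
\item $M$ is a finite torsion-free $S_\infty$-module. It carries an action of $R_{\infty,0}$, whose image in $\End(M)$ equals that of $\mathbf T$. There is an equivariant surjection $M\to\overline\HH^D(X_K,\mathcal V)_\fM$.
\item At a prime of $\mathbf T$ outside the support of $\HH^*(C_\partial)$, the module $M$ is Cohen--Macaulay or zero, and $M/\varpi=\overline M$.
\end{enumerate}
\end{prop}

\begin{proof}
$\HH^D(C)$ is a submodule of a free module, so $M$ is torsion-free. The group $\HH^D_c$ commutes with base change, being the top cohomology. Therefore its image in $\HH^D(C_j(J))$ is a quotient of $\overline\HH^D(X_{K_1(Q_j)},\mathcal V)_\fM\otimes_{\ocal[\Delta_{Q_j}]}S_\infty/J$. The module $M$ is the limit of these images, so (1) follows from lemma \ref{lem-RtoT}.

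For (2), we complete $S_\infty$ at the prime below the given one, and take the summands of $C_c$ and $C$ corresponding to the given prime. They are isomorphic perfect complexes, with amplitude in degrees $\leq D$ and $\geq D$ respectively. So they reduce to a free module in degree $D$.
\end{proof}

\subsection{The patched boundary}
The Galois representations of (E) patch to representations of the ultrapower $\Gamma$ of $G_F$, since the nilpotence degrees are bounded. We will also need characters of $\Gamma$ which have no counterpart on $G_F$.

\begin{lem}\label{lem-characters}
For each $w\mid p$, let $\xi_w:G_{F_w}\to1+\varpi\ocal$ be a crystalline character. There are characters $\xi_j:G_{F,S\cup Q_j}\to1+\varpi\ocal/\varpi^j$ which restrict to $\xi_w$ for $w\mid p$, and which are trivial at the other places of $S_F$.
\end{lem}

\begin{proof}
We lift one power of $\varpi$ at a time. Local lifts exist at $Q_j$ because $|k(q)|\equiv1\bmod p^j$. Apply proposition \ref{prop-TW} (1) to the summand $k(1)$ of $\ad\bar s(1)$. By Poitou--Tate duality, there is no locally trivial non-zero class in $\HH^2(G_{F,S\cup Q_j},k)$, so a global lift exists. For the same reason $\HH^1(G_{F,S\cup Q_j},k)\to\bigoplus_{w\in S_F}\HH^1(F_w,k)$ is surjective, so we can adjust the lift at $S_F$.
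\end{proof}

We write $\xi:\Gamma\to\ocal^\times$ for the limit of the $\xi_j$.

\begin{prop}\label{prop-boundary}
\begin{enumerate}
\item At every prime in the support of $\HH^*(C_\partial)$, the Hecke eigenvalues are those of a reducible representation of $\Gamma$.
\item Let $s:G_{F,S}\to\GL_N(\ocal)$ be a lift of $\bar s$. If the support of $\HH^*(C_\partial)$ has an $\ocal$-point with the Hecke eigenvalues of $s\xi\oplus(s\xi)'$, then $s$ is automorphic.
\end{enumerate}
\end{prop}

\begin{proof}
We use (D) and the Leray filtration for the torus bundles. The number of bundles, the levels of their bases $Y$ at $S$, and the local systems given by the cohomology of the fibers are independent of $j$. Above $Q_j$ the bases have Iwahori level, with coefficients in $S_\infty/J$. The maximal ideals of their Hecke algebras above $\fm$ are non-Eisenstein. By (E) and lemma \ref{lem-level}, the localized complexes of the $Y$ decompose according to the orderings of the Frobenius eigenvalues, and have bounded rank. So they can be patched along the same ultrafilter. A prime in the support of $\HH^*(C_\partial)$ then lies below a prime in the support of one of the resulting complexes $C_Y$. Now (1) follows from (D) and (E).

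In the situation of (2) we may invert $p$. By Kostant's theorem we may then assume that the local system of $C_Y$ comes from an irreducible algebraic representation $\mu$ of $\mathrm{Res}_{F/\qq}\GL_N$. Up to the twist by $\epsilon^{1-N}$, the Galois representation at our point of $C_Y$ is $s\xi$ or $(s\xi)'$. The two cases are symmetric, and we consider the first.

By class field theory, $\xi_j$ is a character of the id\`ele class group which is algebraic on $(\ocal_F\otimes\ZZ_p)^\times$, factors through $\Delta_{Q_j}$ at $Q_j$, and is trivial on the units elsewhere. Multiplication by $\xi_j^{\mp1}\circ\det$ on cohomology modulo $\varpi^j$ gives in the limit an isomorphism of $C_Y$ with the patched complex $C_Y'$ for another algebraic weight $\mu'$. It is semilinear for an automorphism of $S_\infty$, and it twists Galois representations by $\xi^{-1}$. So the support of $\HH^*(C_Y')$ has a point of characteristic zero with Galois representation $s$.

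As $s$ is unramified at $Q_j$, (E) shows that $\ZZ_p^{2Ne}$ acts trivially at this point. The variables $X$ play no role in $C'_Y$, so we may set them to zero. By Nakayama's lemma for perfect complexes, the point lies in the support of the cohomology of $C'_Y\otimes^L_{S_\infty}\ocal$. By lemma \ref{lem-level}, this is the cohomology of $Y$ in weight $\mu'$, at a level prime to all the $Q_j$. We conclude by (E).
\end{proof}

\section{Interior cohomology and the reducible locus}\label{sec-interior}

\subsection{The support of interior cohomology}
Let $\cC$ be an irreducible component of $\Spec R^{loc}_\chi$, or of its special fiber. Let $A_\cC$ be the base change of $R_\infty$ to $\cC$, and let $Z_\cC=\Spec A_{\cC,0}$. By lemma \ref{lem-domain}, $A_\cC$ is a domain. When $\cC$ is a component of $\Spec R^{loc}_\chi$, we have
$$\dim Z_\cC=\big(1+N^2|S_F|+dN(N-1)\big)+\big(2Ne-N^2d+1\big)+\big(Nd-1\big)=\dim S_\infty.$$
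Since $M$ is torsion-free over $S_\infty$, its support is a union of such $Z_\cC$. We say that $\cC=\prod_w\cC_w$ is \emph{automorphic} if $Z_\cC\subseteq\Supp M$.

\begin{lem}\label{lem-seed}
Suppose that $\Pi$ contributes to $\overline\HH^D(X_K,\mathcal V)_\fM$. Then the representations $s_w$ attached to $\rho_\Pi$ lie on a unique component $\cC$, and $\cC$ is automorphic.
\end{lem}

\begin{proof}
Above $p$, the generic fiber of the crystalline ring is regular \cite{Kis}. Away from $p$, $\Pi_w$ is generic, so $\HH^0(F_w,\ad s_w(1))=0$ and $s_w$ is a smooth point \cite[lem. 1.3.2]{BLGGT}. This gives uniqueness. By proposition \ref{prop-patched}, $\Pi$ defines a point of $\Supp M$.
\end{proof}

\subsection{The Galois action}
We fix an automorphic component $\cC$, and put $A=A_\cC$ and $\eta=A_1A_{-1}$. The ultralimit of the rings $R^\square_{Q_j}$, restricted to $\cC$, is the quotient of $A$ by a graded ideal. This ideal is zero in degree $0$ because $Z_\cC\subseteq\Supp M$. It is therefore zero, as $A$ is a domain with $A_{\pm1}\neq0$. We obtain a homogeneous representation $\rho:\Gamma\to\GL_{2N}(A)$.

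Let $U$ be the punctured spectrum of $A_{0,\eta}$. On $U$, the module $A_1$ defines a line bundle $\cL$, and $A_j$ defines $\cL^j$. For $\fp\in U$, a trivialization of $\cL$ at $\fp$ specializes $\rho$ to a representation $\rho_\fp$ over a field of characteristic zero. It is absolutely irreducible, as in lemma \ref{lem-traces}. Let $\tilde\Gamma\subseteq\Gamma$ be the ultrapower of $G_{\tilde F}$, which has finite index. For $\tau$ as in (C), let $\rho^\tau(g)=\rho(\tau^{-1}g\tau)$.

We index the sets $Q_j$ by a fixed set, compatibly with the Frobenius elements in $L'$. Each index $q$ then gives a Frobenius element $\phi_q\in\Gamma$ and a generator of tame inertia $\iota_q\in\tilde\Gamma$.

\begin{lem}\label{lem-monodromy}
\begin{enumerate}
\item $\rho(\iota_q)$ is diagonal in a homogeneous basis, and its eigenvalues are multiplicatively independent modulo $\eta$. We have $\rho^{\tau'}(\tau\iota_q\tau^{-1})=1$ for $\tau'\neq\tau$.
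\item For $\fp\in U$, the image of $\tilde\Gamma$ under $(\rho^\tau_\fp)_\tau$ is Zariski dense in $\GL_{2N}^d$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) we take an eigenbasis of $\rho(\phi_q)$. By proposition \ref{prop-TW} (3), the eigenvalues of $\rho(\iota_q)$ are algebraically independent in $k[[t]]$. The last claim holds because $q$ has degree one and is the only place of $S\cup Q_j$ above its residue characteristic.

Let $H$ be the Zariski closure of $\rho_\fp(\Gamma)$, which is reductive. By (1), the closure of the group generated by $\rho_\fp(\iota_q)$ is a maximal torus of $\GL_{2N}$. So $H^0$ is a Levi subgroup, and it contains all the $\rho_\fp(\phi_q)$. By proposition \ref{prop-TW} (1), the $A_0$-algebra generated by the $\rho(\phi_q)$ surjects onto $\mathrm{M}_N(k)^2$. We lift the matrix units to this algebra. After a homogeneous change of basis, it contains the block diagonal matrices $\mathrm{M}_N(A_0)^2$. Hence $H^0$ is $\GL_{2N}$ or $\GL_N^2$. In the second case each element of $H$ preserves or exchanges the two blocks. The diagonal blocks of $\rho(g)$ are invertible, so $\rho_\fp$ would be reducible. Thus $H^0=\GL_{2N}$.

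The closure in (2) therefore surjects onto each factor. By (1), its intersection with each factor is a normal subgroup containing a maximal torus, so it is the whole factor.
\end{proof}

The following theorem is the key step of the paper.

\begin{thm}\label{thm-key}
If $\cC$ is automorphic, then $\eta$ lies in the support of $\HH^*(C_\partial)$.
\end{thm}

\begin{proof}
Assume that it does not. The prime $\eta$ lies above the generic point of $\cC$, and $R^{loc}_\chi$ acts on $M$ through its reduced quotient. So $M_\eta$ is a module over the domain $A_{0,\eta}$, which has dimension $Nd-1=a+b-1$. It has full support, and by proposition \ref{prop-patched} it is maximal Cohen--Macaulay. In particular it is torsion-free.

The Galois action on \'etale cohomology gives an $A_{0,\eta}$-linear action of $\tilde\Gamma$ on $M_\eta$, which we twist by $\kappa^{-1}$. Let $V=\bigotimes_\tau\wedge^N\rho^\tau$. This is a graded free module, and it defines a vector bundle $V_U$ on $U$. By (C), each element of $\tilde\Gamma$ is killed on $M_\eta$ by its characteristic polynomial on $V$. By lemmas \ref{lem-monodromy} and \ref{lem-isotypic}, the generic fiber of $M_\eta$ is a sum of copies of that of $V_U$. As $M_\eta$ is torsion-free, $A_{0,\eta}[\tilde\Gamma]$ acts on it through its image in $\End(V)$.

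Every fiber of $V_U$ is absolutely irreducible by lemma \ref{lem-monodromy}. So over $U$ this image is the full sheaf of endomorphisms of $V_U$. By Morita equivalence,
$$M_\eta|_U\simeq V_U\otimes\cN$$
for a non-zero coherent sheaf $\cN$ on $U$.

Number the $\tau$ as $\tau_1,\dots,\tau_d$, fix an index $q$, and let $\gamma=\prod_i\tau_i\iota_q^{2^i}\tau_i^{-1}$. By lemma \ref{lem-monodromy} (1), $\gamma$ is diagonal in a homogeneous basis of $V$, and its eigenvalues are distinct modulo $\eta$. The projectors onto the basis vectors therefore lie in $A_{0,\eta}[\gamma]$. Each of them cuts out a direct summand of $M_\eta$ whose restriction to $U$ is $\cN\otimes\cL^j$, where $j$ is given by the degree of the basis vector. The basis of $\wedge^N\rho$ has $N+1$ consecutive degrees, so we obtain $Nd+1$ consecutive values of $j$. All these summands have depth $a+b-1$. By lemma \ref{lem-domain} (3) we can apply lemma \ref{lem-window}, and we get $\cN=0$. This is a contradiction.
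\end{proof}

\subsection{Classicality}

\begin{thm}\label{thm-classicality}
Let $\cC$ be an automorphic component, and let $s:G_{F,S}\to\GL_N(\ocal)$ be a lift of $\bar s$. Assume that $s|_{G_{F_w}}$ lies on $\cC_w$ for $w\nmid p$. For $w\mid p$, assume that $s|_{G_{F_w}}\otimes\xi_w$ lies on $\cC_w$, for some crystalline character $\xi_w$ with trivial reduction. Then $s$ is automorphic.
\end{thm}

\begin{proof}
Let $\xi_j$ be as in lemma \ref{lem-characters}. The representations $s\xi_j\oplus(s\xi_j)'$, with their standard framings, define maps $R^\square_{Q_j}\to\ocal/\varpi^j$. Their limit is an $\ocal$-point of $A_{\cC,0}/\eta$. By theorem \ref{thm-key} it lies in the support of $\HH^*(C_\partial)$, which is closed. We conclude by proposition \ref{prop-boundary} (2).
\end{proof}

\subsection{Ordinary cusp forms}
We now construct the cusp forms from which we will start. We consider two further conditions on the weights.
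\begin{itemize}
\item[(W2)] For each $v\in S_p$ and each $i$, the algebraic character of $\ocal_{F_{\tilde v}}^\times$ given by the $i$-th smallest elements of the $H_\tau$ is trivial modulo $\varpi$.
\item[(W3)] No $H_\tau$ contains two consecutive integers. There are two embeddings $\tau,\tau'$ such that no sum $\sum_{h\in H_\tau}\pm h$ equals a sum $\sum_{h\in H_{\tau'}}\pm h$.
\end{itemize}
Under (W3), every algebraic representation of the Levi which occurs in Kostant's formula has a central character of infinite order on $\ocal_F^\times$. Hence the boundary cohomology at $\fm$ is torsion.

\begin{prop}\label{prop-ordinary}
Assume (W1), (W2) and (W3), and that $k(v)^\times$ has at least $N$ characters of $p$-power order for $v\in S_r$. Assume that $\bar s\simeq\bar r_\pi$, where $\pi$ is ordinary, Iwahori-spherical, unramified outside $S_p\cup S_r$, and of weight trivial modulo $\varpi$ on the diagonal torus of $\GL_N(\ocal_F\otimes\ZZ_p)$. For each $w$ above $S_r$, choose a component $\cC_w$ of the unipotent lifting ring. Then there is a $\Pi$ contributing to $\overline\HH^D(X_K,\mathcal V)_\fM$ which is ordinary, unramified outside $S_r$, and such that $s_w$ lies on $\cC_w$ for all $w$ above $S_r$.
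\end{prop}

\begin{proof}
We work in the ordinary case of section \ref{sec-coho}.

\emph{Step 1: $M\neq0$.} We pass to Iwahori level at $p$. Let $\nu$ be the Kostant representative which is trivial at the places of one of the sets $S^\pm$ and longest at the places of the other. Its length is $D/2$. Let $\mu$ be the corresponding weight of $\GL_N$. By \cite[thm. 5.4.3]{ACC}, the Satake transform twisted by $\nu$ carries the eigensystems in $\HH^i(Y,\mu)^{ord}$ at a non-Eisenstein maximal ideal to eigensystems in $\HH^{i+D/2}(\partial X,\mathcal V)^{ord}$. Under this transform the operator $U_{v,N}$ becomes central in the Levi. Its eigenvalue modulo $\varpi$ is thus the Frobenius value of $\det\bar s$ for one choice of $\nu_v$, and that of $\det\bar s'$ for the other. (The cyclotomic twists are trivial by (R4).) We choose $\nu$ so that this eigenvalue is $\theta_{v,N}$ for all $v$.

We claim that $\HH^{D/2}(Y,\mu)^{ord}$ is non-zero at the maximal ideal of $\bar s\bar\epsilon^{1-N}$. Let $\mu_0$ be the weight of the corresponding twist of $\pi$. By (W2) and Hida's independence of the weight \cite[\S5.2]{ACC}, the ordinary complexes in weights $\mu$ and $\mu_0$ agree modulo $\varpi$. In weight $\mu$, the group $\HH^i$ is finite, with $t_i$ generators. In weight $\mu_0$ it has rank $e_i$, and its torsion has $u_i$ generators. Then $t_i+t_{i+1}=e_i+u_i+u_{i+1}$. By (E), $e_i=e_*\binom{Nd-1}{i-i_0}$ with $e_*>0$ and $i_0=dN(N-1)/2$. It follows that
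$$t_i=u_i+e_*\binom{Nd-2}{i-1-i_0}.$$
This is positive for $i=D/2=i_0+Nd/2$, which proves the claim.

By (A), $\HH^D(X,\mathcal V)_\fm$ is torsion-free and surjects onto $\HH^D(\partial X,\mathcal V)_\fm$. By (W3) it is rationally interior. So there is an ordinary cuspidal $\Pi$ with these eigenvalues modulo $\varpi$. Its weights are not consecutive, so it is unramified at $p$. The value of $U_{v,N}$ determines the order of its residual characters, so it contributes to $\overline\HH^D(X_K,\mathcal V)_\fM$.

\emph{Step 2: changing the components at $S_r$.} We use Taylor's Ihara avoidance. Choose $\chi$ with $N$ distinct characters at each $w$ above $S_r$. By \cite[prop. 3.1]{Tay}, the lifting ring at $w$ is irreducible for this $\chi$. It has the same special fiber as the unipotent lifting ring. Each component of this special fiber lies on a unique component of the unipotent ring.

We patch for $1$ and for $\chi$ with the same choices, and get modules $M_1$ and $M_\chi$ with the same $\overline M$. Let $\cD=\cD_p\times\cD_r$ be a component of the special fiber of $R^{loc}_\chi$; we omit the smooth factors at $S_a$. By lemmas \ref{lem-domain} and \ref{lem-traces}, $\rho$ is absolutely irreducible at the generic point of $Z_\cD$. Propositions \ref{prop-boundary} (1) and \ref{prop-patched} (2) then show that
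$$Z_\cD\subseteq\Supp M_1\iff Z_\cD\subseteq\Supp\overline M\iff Z_\cD\subseteq\Supp M_\chi.$$
By step 1 this holds for some $\cD_p\times\cD_r$. By irreducibility of the rings for $\chi$, it holds for $\cD_p\times\cD'_r$ with $\cD'_r$ arbitrary. We take $\cD'_r$ inside $\prod\cC_w$. It follows that there is an automorphic component $\cC$ for $M_1$ with the prescribed factors above $S_r$.

\emph{Step 3.} The map $Z_\cC\to\Spec S_\infty$ is finite and dominant, hence surjective. Choose a point of characteristic zero above the augmentation. It lies in the support of $\HH^D(C_c)\otimes_{S_\infty}E=\HH^D_c(X_K,\mathcal V)_\fM[1/p]$, which is interior by (W3). This gives $\Pi$. It is unramified at $S_a$ because $\rho_\Pi$ is.
\end{proof}

\section{Application: Hodge symmetry}

\subsection{Proof of theorem \ref{thm-lifting}}\label{sec-change}
We use a variant of the tensor product trick of Harris \cite{Har}, \cite[\S4.1]{BLGGT}. In its usual form this trick requires a Hecke character whose weights reproduce those of $r$, and so it presupposes symmetry. Here the weights of $r$ are carried instead by an ordinary cusp form on $\mathrm{U}(n,n)$.

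\subsubsection{Preliminary base change}
By solvable base change and descent \cite[prop. 6.5.13]{ACC}, we may replace $F$ by $FF_0$, where $F_0/\qq$ is solvable, CM or totally real, and linearly disjoint from a given Galois extension containing $L_r$. This preserves the hypotheses. We can prescribe finitely many completions of $F_0$ \cite[lem. 4.1.2]{CHT}.

Let $S_r$ be the set of places of $F^+$ above a finite set of primes different from $p$, large enough that $r$ and $\pi$ are unramified outside $S_p\cup S_r$. We may assume that:
\begin{itemize}
\item Above $S_p\cup S_r$, the representations $\bar r$ and $\bar\epsilon$ are trivial, and $\pi$ is Iwahori-spherical.
\item For $w$ above $S_r$, $r$ is unipotently ramified and $k(w)^\times$ has at least $n$ characters of $p$-power order.
\item For $w\mid p$, $r|_{G_{F_w}}$ is crystalline and connected to a sum of characters $\bigoplus_{i=1}^n\alpha_{w,i}$. The weight of $\pi$ is trivial modulo $\varpi$.
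\item $F^+$ contains a real quadratic field in which $p$ splits. Its two places above $p$ define the partition $S_p=S^+\sqcup S^-$.
\end{itemize}

\subsubsection{An induced representation}
Let $\ell$ be a prime at which $\bar r$ is decomposed generic. Choose primes $m>2n$ and $\ell_0>2nm$, both larger than $p$ and than the degree of the Galois closure of $L_r$. Let $\zeta$ have order $\ell_0$. Let $K_0/\qq$ be cyclic of degree $m$ and split at $\ell$ and at the primes below $S_p\cup S_r$. By the Grunwald--Wang theorem, there is a character $\psi_0:G_{K_0}\to\langle\zeta\rangle$ which is unramified at the following places, with the following Frobenius values:
\begin{itemize}
\item $\zeta$ at all places above the primes below $S_p\cup S_r$;
\item $\zeta,\zeta^2,\dots,\zeta^m$ at the places above $\ell$;
\item $\zeta,1,\dots,1$ at the places above one further split prime.
\end{itemize}
Then $\Ind\psi_0$ has image $\langle\zeta\rangle\wr\ZZ/m$. We make another base change, split at $\ell$ and below $S_p\cup S_r$, and disjoint from the field cut out by $\Ind\psi_0$. We arrange that $F_1=FK_0$ is unramified over $F$ and that $\psi_0$ is unramified over $F_1$. By adjoining imaginary quadratic fields as in \cite[\S6.5]{ACC}, we also arrange the splitting condition of section \ref{sec-residual} for $F$ and $F_1$.

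We consider the two representations
$$\bar s_1=\bar r|_{G_{F_1}}\otimes\bar\psi_0\quad\text{of rank }n,\qquad\bar s=\Ind_{F_1}^F\bar s_1=\bar r\otimes\Ind\bar\psi_0\quad\text{of rank }N=nm.$$
Both satisfy (R1)--(R5). We check this for $\bar s$, the other case being simpler. The relevant Galois group is the product of $\Gal(L_r/F)$ and $\langle\zeta\rangle\wr\ZZ/m$, and the order of the second factor is prime to $p$ and to the order of the first. This gives (R1) and (R3). The prescribed values of $\psi_0$ give (R4) and (R5). For (R2), consider the $y\in\langle\zeta\rangle\wr\ZZ/m$ whose eigenvalues and their inverses are $2m$ distinct numbers. They include $\mathrm{diag}(\zeta,\dots,\zeta^m)$ and all non-diagonal $y$ with $y^m\neq1$, so the algebras $k[y]$ span $\mathrm{M}_m(k)$. If $\sigma$ is as in hypothesis (2), then $(\sigma,y)$ is regular and generates the algebra $k[\bar r(\sigma)]\otimes k[y]$. This proves (R2).

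\subsubsection{Choice of the weights}
For $v\in S_p$, let $w_1,\dots,w_m$ be the places of $F_1$ above $\tilde v$. For $\tau:F\to E$ inducing $\tilde v$, let $\tau_j$ be its extension to $F_1$ inducing $w_j$. We read the indices $j$ modulo $m$. Choose positive integers $y_{\tau,j}$, increasing in $j\in[1,m]$, which together form a sufficiently rapidly increasing sequence. There is an algebraic Hecke character $\psi_1$ of $F_1$ with weight $y_{\tau,j}$ at $\tau_j$ and $-y_{\tau,j}$ at $\tau_jc$. Replacing it by a power, we may assume that it is crystalline above $p$, unramified elsewhere, and residually trivial. We put
$$\psi=\psi_0\psi_1,\qquad s=r\otimes\Ind_{F_1}^F\psi.$$
Let $m_v$ be an integer which is much larger in absolute value than all the $y_{\tau,j}$, negative for $v\in S^+$ and positive for $v\in S^-$. We define weights for $\bar s_1$ by
\begin{align*}
h_{\tau_j}&=\{\HT_\tau(\alpha_{\tilde v,i})+y_{\tau,j+i}+m_v\mid1\leq i\leq n\},\\
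h_{\tau_jc}&=\{\HT_{\tau c}(\alpha_{\tilde v^c,i})-y_{\tau,j+n+i}\mid1\leq i\leq n\}.
\end{align*}
Condition (W1) holds by the choice of $m_v$. The order of the elements of $H_{\tau_j}$ is determined by the indices of the $y$'s, so it does not depend on $\tau$. The $i$-th smallest elements are therefore the weights of a single residually trivial crystalline character, which gives (W2). Finally $H_{\tau_j}$ involves $2n$ different numbers $y_{\tau,*}$, and different $\tau$ involve different numbers. This gives (W3).

\subsubsection{End of the proof}
We apply proposition \ref{prop-ordinary} to $\bar s_1$ over $F_1$, using the twist by $\psi_0$ of the base change of $\pi$. At each place $w$ above $S_r$ we choose a component containing $r\otimes\psi$. We obtain an ordinary conjugate self-dual $\Pi_1$ on $\GL_{2n}/F_1$. Let $\Pi$ be its automorphic induction to $F$ \cite{AC}. It is cuspidal, since the conjugates of $\bar\rho_{\Pi_1}$ are distinct. It is conjugate self-dual and unramified outside $S_r$. Its weights are the unions over $j$ of those of $\Pi_1$, namely
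$$h_\tau=\HT_\tau(s)+m_v,\qquad h_{\tau c}=\HT_{\tau c}(s).$$
In particular $\Pi$ is regular algebraic and $\rho_\Pi=\Ind_{F_1}^F\rho_{\Pi_1}$. The places of $S_p\cup S_r$ split in $F_1$. So $\rho_\Pi$ satisfies $(*)$, and each of its local pieces $s_w$ is the sum of the pieces of $\rho_{\Pi_1}$ at the places above $w$. By (B) and lemma \ref{lem-seed}, $\Pi$ determines an automorphic component $\cC$ for $\bar s$.

We compare $\cC$ with $s$. Let $w$ lie above $S_r$. Direct sum maps the product of the chosen components to an irreducible set containing both $s|_{G_{F_w}}$ and $s_w$. Hence $s|_{G_{F_w}}$ lies on $\cC_w$. At $S_a$ there is only one component.

Above $p$ we use the properties of connectedness listed in \cite[\S1.4]{BLGGT}. The pieces of $\rho_{\Pi_1}$ are ordinary and crystalline with scalar reduction. Each is therefore connected to the sum of its characters, and these may be changed by residually trivial unramified twists. Summing over $j$, we find that $s_{\tilde v}$ is connected to
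$$\bigoplus_{i,j}\alpha_{\tilde v,i}\,\psi_{w_{j+i}}\,\epsilon^{-m_v}=\Big(\bigoplus_i\alpha_{\tilde v,i}\Big)\otimes\Big(\bigoplus_j\psi_{w_j}\Big)\otimes\epsilon^{-m_v}.$$
This is connected to $s|_{G_{F_{\tilde v}}}\otimes\epsilon^{-m_v}$. In the same way $s_{\tilde v^c}$ is connected to $s|_{G_{F_{\tilde v^c}}}$.

Theorem \ref{thm-classicality}, with $\xi_{\tilde v}=\epsilon^{-m_v}$ and $\xi_{\tilde v^c}=1$, shows that $s$ is automorphic. The corresponding cuspidal representation is invariant under twisting by the characters of $\Gal(F_1/F)$. By \cite{AC} it is induced from a cuspidal representation of $\GL_n/F_1$, which is regular algebraic because $m$ is odd. Up to a cyclotomic twist, the Galois representation of the latter is a constituent of $s|_{G_{F_1}}$, hence the twist of $r|_{G_{F_1}}$ by a conjugate of $\psi$. So $r|_{G_{F_1}}$ is automorphic. By solvable descent, so is $r$. \qed

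\subsection{Proof of theorem \ref{thm-main}}
We may replace $F$ by $\tilde F$. If $\tilde F$ is totally real, we also adjoin an imaginary quadratic field disjoint from the Galois closure of $L_r$. Thus $F$ is imaginary CM and Galois over $\qq$. Let $\tilde L$ be the Galois closure of $L_r$ over $\qq$. By \cite[thm. 1.1]{Qia} there is a Galois CM extension $F'/F$, linearly disjoint from $\tilde L$, over which $\bar r$ is ordinarily automorphic. We check the first four hypotheses of theorem \ref{thm-lifting} over $F'$.

Let $G'$ be the last term of the derived series of $\Gal(\tilde L/F)$. The conjugates of $\bar r$ map it to a product of copies of $\mathrm{PSL}_n(k')$, surjectively on each factor. Its image is therefore a product of diagonally embedded copies of this simple group. Automorphisms of $\mathrm{PSL}_n(k')$ preserve the property of having distinct eigenvalues. So some $\sigma\in G'$ has distinct eigenvalues in every conjugate of $\bar r$. Note that $\bar\epsilon(\sigma)=1$.

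Each conjugate of $G_{F'}$ under $G_\qq$ is normal in $G_F$ and surjects onto $\Gal(\tilde L/F)$. Taking iterated commutators, we see that the image of their intersection contains $G'$. So there are primes with Frobenius $\sigma$ which split completely in $F'$. This gives (4). The span in (2) is stable under $\SL_n(k')$ and contains $1$ and a non-scalar matrix. Since $\ad^0\bar r$ is irreducible, this gives (2).

The group $\Gal(L_r/F)$ has a normal subgroup of index prime to $p$ which is contained in $\SL_n(k')^2$ and surjects onto both factors. By Goursat's lemma this subgroup is either $\SL_n(k')^2$ or a central extension of $\SL_n(k')$ by a group of order prime to $p$. As $p\geq7$ and $p\nmid n$, we have $\HH^1(\SL_n(k'),\mathrm{M}_n(k))=0$ \cite{CPS}. This gives (1). By the same description, the abelianization of the projective image of $(\bar r,\bar r^c)$ has exponent dividing $n$. Since $[F(\zeta_p):F]\nmid n$, this gives (3).

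By theorem \ref{thm-lifting}, $r|_{G_{F'}}\simeq r_{\pi'}$ for a regular algebraic cuspidal $\pi'$, of some weight $\lambda$. This is point (2) of the theorem. By the main theorem of \cite{AHTW},
$$\HT_\tau(r_{\pi'})=\{\lambda_{\tau,i}+n-i\mid1\leq i\leq n\}.$$
By Clozel's purity lemma \cite[lem. 4.9]{Clo}, $\lambda_{\tau,i}+\lambda_{\tau c,n+1-i}$ is independent of $\tau$ and $i$. This is point (1).

Suppose finally that the original field is totally real. Then $\pi'$ descends to the maximal totally real subfield of $F'$, and the Galois representation of the descent is a twist of $r$ by a character of order at most two. By \cite{CLH}, complex conjugations have trace $0$ or $\pm1$ on such a representation. This is point (3). \qed

\subsection{Proof of corollary \ref{coro-systems}}
A regular system of rank two is not a twist of an Artin representation. So by \cite[lem. 7.1.2]{ACC} it is either induced or strongly irreducible. In the first case the corollary follows from the purity of algebraic Hecke characters. In the second case, \cite[lem. 7.1.3]{ACC} shows that the residual image over $\tilde F$ contains $\SL_2(\mathbb{F}_p)$ for a set of primes $p$ of density one. For large $p$ in this set, the image has the required form by Dickson's classification. Moreover $p$ is then unramified in $F$ and the representation is Fontaine--Laffaille, hence potentially diagonalizable. So theorem \ref{thm-main} applies. \qed

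\end{document}
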